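\documentclass[reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ep}{\varepsilon}
\newcommand{\trace}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\clg}[1]{\left\lceil#1\right\rceil}
\newcommand{\ppp}{\mathcal{P}}
\newcommand{\sss}{\mathcal{S}}
\newcommand{\fff}{\mathcal{F}}
\newcommand{\bG}{\bar\Gamma}

\title[Arithmetic structure in the Abelian sandpile]{Arithmetic structure in the Abelian sandpile\\ on periodic graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

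\begin{document}

\begin{abstract}
The scaling limit of the Abelian sandpile is governed by the set $\Gamma$ of \emph{stabilizable} matrices. On $\Z^2$ this set is described by an Apollonian circle packing. We prove structure theorems for $\Gamma$ on every periodic graph in every dimension $d$. A rational matrix lies in $\bar\Gamma$ whenever its period cell carries at most $d-1$ more chips than edges; on $\Z^2$ this single inequality produces all the Apollonian circles. Rational points are dense in $\partial\Gamma$, every algebraic piece of the \emph{sandpile PDE} is a Monge--Amp\`ere equation with integer coefficients, and every isolated peak of $\Gamma$ is rational. We characterize the isolated peaks of all periodic plane graphs by a finite test, and we find infinitely many isolated peaks for each $\Z^d$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
In the Abelian sandpile \cite{BTW}, a vertex holding at least as many chips as it has edges sends one chip along each of them. A tall stack of chips on $\Z^d$ spreads into an intricate figure, and Pegden and Smart \cite{PS13} proved that this figure has a scaling limit. The limit solves an obstacle problem for the \emph{sandpile PDE}
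\begin{equation}\label{e.pde}
D^2u\in\partial\Gamma .
\end{equation}
All that the equation remembers about the lattice is the set $\Gamma$, which we now define in general.

A \emph{periodic graph} is a connected, locally finite, undirected graph $G=(V,E)$ on which $\Z^d$ acts freely with finitely many orbits. Multiple edges are allowed and loops are not. We take $d\ge2$, and write $n_0$ and $m_0$ for the numbers of orbits of vertices and edges. Place the vertices in $\R^d$ equivariantly, with one vertex at the origin and each vertex at the barycenter of its neighbors \cite{KS}. The positions solve a rational linear system and so are rational. We use the same symbol for a vertex and its position, and for a directed edge and its vector.

Let $\Delta u(x)=\sum_{x'\sim x}(u(x')-u(x))$, and call $u:V\to\Z$ \emph{stable} if $\Delta u\le\deg-1$. For $A$ in the space $S_d$ of real symmetric matrices put $q_A(x)=\frac12x\cdot Ax$. The set of \emph{stabilizable} matrices is
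\[
\Gamma=\{A\in S_d : \text{some stable $u$ satisfies } u\ge q_A\}.
\]
We work with its closure $\bG$, which is the same for every equivariant placement of the vertices. It contains the cone $A^\downarrow=\{B: B\le A\}$ below each of its points, where $\le$ is the semidefinite order.

For $\Z^2$ the set $\bG$ is known. Let $\mathcal B$ be the Apollonian packing generated by the lines $x_1=0$, $x_1=2$ and the unit circle centered at $(1,0)$, together with its translates by $2\Z\times\{0\}$. Let $\ppp$ consist of the matrices
\begin{equation}\label{e.circle}
I+\frac12\begin{bmatrix}c^{-1}+a&b\\ b&c^{-1}-a\end{bmatrix}
\end{equation}
for which $\mathcal B$ has a circle of center $(a,b)$ and curvature $c>0$. Levine, Pegden and Smart \cite{LPS16,LPS17} proved that $\bG$ is the closure of $\bigcup_{P\in\ppp}P^\downarrow$, and used this to build fractal solutions of \eqref{e.pde}. Their proof assembles a periodic sandpile for each circle by a long recursion. Bou-Rabee \cite{BR} treated the directed $F$-lattice by a different recursion. Each construction is fitted to its own lattice.

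Problem 1 of \cite{LPS16} reports that computations on the triangular lattice also show isolated peaks. It asks for the structure of these peaks, and what happens on other graphs. This article gives answers that hold for all periodic graphs at once, including the lattices $\Z^d$ with $d\ge3$.

\subsection{Stabilizability by counting}
Define
\[
T(A)=\sum_{e\in E/\Z^d}e\cdot Ae,\qquad L=\{\ell\in\R^d:\ell\cdot e\in\Z\text{ for every edge } e\}.
\]
Then $T(A)$ is the sum of $\Delta q_A$ over $V/\Z^d$, and $L$ has finite index in $\Z^d$. A rational matrix $A$ has a \emph{period lattice} $\Lambda_A=\{y\in\Z^d:Ay\in L\}$ of finite index $N(A)$. Its \emph{excess} is
\[
\kappa(A)=N(A)\,\bigl(T(A)-m_0\bigr).
\]
This is an integer: it is the number of chips that $\Delta q_A$ puts on the torus $G/\Lambda_A$, minus the number of edges of that torus. For the lattice $\Z^d$ we have $L=\Z^d$ and $\kappa(A)=N(A)(\trace A-d)$.

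\begin{theorem}[Small Excess]\label{t.excess}
On any periodic graph, every rational matrix $A$ with $\kappa(A)\le d-1$ belongs to $\bG$. There is a stable function $u=q_A+O(1+|x|)$ whose Laplacian is periodic.
\end{theorem}

The case $\kappa<0$ is the familiar fact that a sandpile with fewer chips than edges stabilizes \cite{BLS}. The theorem says that the $d$ free parameters in the linear part of $u$ pay for $d$ more chips. The bound is sharp, since on $\Z^d$ the matrix $2I$ has excess $d$ and lies outside $\bG$.

\begin{corollary}\label{c.lattice}
\begin{enumerate}
\item On $\Z^2$, every matrix in $\ppp$ has excess $1$, and hence lies in $\bG$.
\item On $\Z^d$ with $d\ge3$, let $N$ be prime and let $v\in\Z^d$ satisfy $|v|^2\equiv1\pmod N$. Every $A\in S_d$ with $\trace A=d+1/N$ and $A\equiv v\otimes v/N$ modulo integer matrices lies in $\bG$. The closure of this family contains the hyperplane $\{\trace A=d\}$. Consequently $\partial\bG$, on which $\trace A\ge d$, meets this hyperplane in a nowhere dense set.
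\end{enumerate}
\end{corollary}

Part (1) recovers the existence half of the theorem of \cite{LPS17} with no recursion. So the Apollonian circles are one instance of a phenomenon present in all dimensions.

\subsection{The sandpile PDE}
Our next two results restrict the shape of $\partial\bG$. Call $\{A+t\,w\otimes w:t\in\R\}$ a \emph{rational null line} if $A$ and $w\neq0$ have rational entries.

\begin{theorem}[Rational Points]\label{t.rational}
On any periodic graph, every rational null line contains a rational point of $\partial\bG$.
\end{theorem}

A \emph{Monge--Amp\`ere polynomial} on $S_d$ is a linear combination of minors of all orders, the constant $1$ included.

\begin{theorem}[Monge--Amp\`ere Structure]\label{t.MA}
On any periodic graph, let $F$ be an irreducible real polynomial that vanishes on a nonempty relatively open subset of $\partial\bG$. Then $F$ is a multiple of a Monge--Amp\`ere polynomial with integer coefficients.
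\end{theorem}

In dimension two, for instance, an algebraic piece of \eqref{e.pde} can only have the form
\[
\alpha\,(u_{11}u_{22}-u_{12}^2)+\beta_1u_{11}+\beta_2u_{12}+\beta_3u_{22}+\gamma=0
\]
with integer coefficients, whatever the graph.

\subsection{Peaks}
We call $P$ an \emph{isolated peak} if $\bG$ coincides with $P^\downarrow$ in a neighborhood of $P$. The matrices in $\ppp$ are isolated peaks for $\Z^2$, because their cones are disjoint above the plane $\{\trace A=2\}$.

For rational $A$, call $b\in\R^d$ an \emph{admissible slope} if some stable $u$ satisfies $u\ge q_A+b\cdot x$. Write $\sss(A)$ for the set of admissible slopes. We will see that $\sss(A)$ is $L$-periodic, and that modulo $L$ it is a finite union of rational polytopes which can be computed from $G$ and $A$. A \emph{periodic plane graph} is a periodic graph with $d=2$ that can be drawn without crossings so that $\Z^2$ acts by translations.

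\begin{theorem}[Structure Of Peaks]\label{t.peaks}
On any periodic graph, an isolated peak $P$ is rational, has $\kappa(P)\ge d-1$, and has $\sss(P)/L$ finite and nonempty. On a periodic plane graph the converse holds: $P$ is an isolated peak if and only if $P$ is rational and $\sss(P)/L$ is finite and nonempty.
\end{theorem}

Thus every isolated peak carries a periodic sandpile, and one algorithm lists exactly the isolated peaks of any plane lattice. The matrices of excess $d-1$ supplied by Theorem~\ref{t.excess} have the least excess that an isolated peak can have. The same method identifies open pieces of the sandpile PDE in every dimension.

\begin{theorem}[Peaks In Every Dimension]\label{t.product}
Let each of $P_1,\dots,P_k$ be either a member of $\ppp$ or the $1\times1$ matrix $(1)$, with sizes adding up to $d$. Then
\[
P=P_1\oplus\dots\oplus P_k+(k-1)\,e_1\otimes e_1
\]
is an isolated peak for $\Z^d$. In particular, $\Z^d$ has isolated peaks with infinitely many different traces.
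\end{theorem}

These results stop short of a full description. We do not determine all of $\bG$ for any new lattice, and we do not show that algebraic pieces are dense in $\partial\bG$; see Section~\ref{s.Q}.

\subsection{Overview}
Section~\ref{s.prelim} replaces stable functions by a real-valued relaxation. In the language of chip-firing \cite{BN}, this is the passage to effective divisors on a metric graph \cite{GK,MZ}. Section~\ref{s.excess} proves Theorem~\ref{t.excess} by a degree argument, which is a relative form of tropical Jacobi inversion \cite{MZ}. Section~\ref{s.rational} reduces Theorem~\ref{t.rational} to a maximum mean cycle in a finite directed graph, and Section~\ref{s.MA} combines it with Hilbert's irreducibility theorem. Sections~\ref{s.peaks} and~\ref{s.product} treat peaks.

Our use of touching paraboloids follows the work of Pegden and Smart \cite{PS20} on the patterns of $\Z^2$; Kalinin \cite{Kal} uses a related contact argument. The loose sets of Section~\ref{s.peaks} generalize forbidden subconfigurations, called forts in Lupercio's study \cite{Lup} of periodic sandpiles on $\Z^2$. The relation between Apollonian circles and lattices goes back to Stange \cite{Stange}. The theorem of \cite{LPS17} is used only for Theorem~\ref{t.product}.

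\section{Preliminaries}\label{s.prelim}

For a directed edge $e$ from $x$ to $x'$ put $\nabla f(e)=f(x')-f(x)$. Let $E(x)$ be the set of directed edges leaving $x$, and let $r$ be the greatest length of an edge. For $\ell\in L$ the function $\ell\cdot x$ is harmonic and integer-valued on $V$.

\subsection{Supersolutions}
A function $f:V\to\R$ is a \emph{supersolution} if
\begin{equation}\label{e.super}
\sum_{e\in E(x)}\clg{\nabla f(e)}\le\deg x-1\qquad\text{for all }x\in V.
\end{equation}
The integer-valued supersolutions are the stable functions.

\begin{lemma}\label{l.basic}
\begin{enumerate}
\item If $f$ is a supersolution, then $\clg f$ is stable.
\item Supersolutions are preserved by translations, by adding real constants or functions $\ell\cdot x$ with $\ell\in L$, by pointwise limits, and by infima that are everywhere finite.
\item If $f$ is a supersolution, $f\ge g$ and $|\Delta g|\le C$, then on the ball of radius $R$ about a vertex $x$ the function $f-g$ has a computable bound in terms of $G$, $C$, $R$ and $(f-g)(x)$.
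\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from $\clg a-\clg b\le\clg{a-b}$. For (2), the ceiling is nondecreasing and lower semicontinuous. To check an infimum at $x$, use a sequence of the given functions whose values at $x$ tend to the infimum. For (3), the function $v=f-g\ge0$ has $\Delta v\le\deg+C$. So $v(x')\le(v(x)+1)\deg x+C$ for $x'\sim x$, and we iterate.
\end{proof}

In particular, $b\in\sss(A)$ exactly when $f-q_A-b\cdot x$ is bounded below for some supersolution $f$. For rational $A$ and $y\in\Lambda_A$ put
\begin{equation}\label{e.shift}
f^y(x)=f(x+y)-Ay\cdot x-q_A(y).
\end{equation}
This is a supersolution when $f$ is, and $(f^y-q_A)(x)=(f-q_A)(x+y)$.

\begin{lemma}[Contact]\label{l.contact}
Let $A$ be rational and let $C,\eta>0$. The following holds for all small $\lambda>0$. If a supersolution $f$, a vertex $x_0$ and $b\in\R^d$ satisfy
\[
(f-q_A)(x)\ge(f-q_A)(x_0)+b\cdot(x-x_0)-\tfrac\lambda2|x-x_0|^2-C\qquad\text{for all }x,
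\]
then $\sss(A)$ has a point within distance $\eta$ of $b$.
\end{lemma}

\begin{proof}
Take counterexamples with $\lambda\to0$. Using \eqref{e.shift} and Lemma~\ref{l.basic}(2), and passing to a subsequence, we may assume that $x_0$ is fixed, $f(x_0)=0$, and $b\to b_\infty$. By Lemma~\ref{l.basic}(3) a subsequence of the functions $f$ converges. The limit shows that $b_\infty\in\sss(A)$, a contradiction.
\end{proof}

\subsection{Slopes}
Let $A$ be rational. A \emph{pattern of slope $b$} is a supersolution $f$ for which $f-q_A-b\cdot x$ is $\Lambda_A$-periodic. A \emph{bound} is an integer-valued function $I$ on directed edges, not necessarily antisymmetric, such that $I-\nabla q_A$ is $\Lambda_A$-periodic and $\sum_{e\in E(x)}I(e)\le\deg x-1$ for all $x$. Any $f$ with $\nabla f\le I$ is a supersolution. Every pattern satisfies $\nabla f\le I$ for the bound $I=\clg{\nabla f}$.

A closed walk $C$ in the torus $G/\Lambda_A$ has a \emph{displacement} $y_C\in\Lambda_A$, the sum of its edge vectors. Let $\sss_I$ be the set of slopes of patterns with $\nabla f\le I$. A system of difference inequalities on a finite directed graph is solvable exactly when it has no negative cycle. Hence
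\begin{equation}\label{e.polytope}
\sss_I=\Bigl\{b: b\cdot y_C\le\sum_{e\in C}(I-\nabla q_A)(e)\text{ for all simple directed cycles $C$}\Bigr\}.
\end{equation}
The displacements span $\R^d$ and come in opposite pairs, so $\sss_I$ is a rational polytope, possibly empty.

\begin{proposition}\label{p.slopes}
Let $A$ be rational.
\begin{enumerate}
\item Every admissible slope is the slope of a pattern.
\item There is a computable finite list of bounds $I$ with $\sss(A)=L+\bigcup_I\sss_I$.
\item $A\in\bG$ if and only if $\sss(A)\ne\emptyset$. In that case some stable $u=q_A+O(1+|x|)$ has periodic Laplacian.
\end{enumerate}
\end{proposition}

\begin{proof}
If $f\ge q_A+b\cdot x$ is a supersolution, then $\inf_{y\in\Lambda_A}(f^y-b\cdot y)$ is a pattern. This gives (1). Suppose $b$ lies in a bounded fundamental domain of $L$, and normalize the periodic function $f-q_A-b\cdot x$ to have minimum $0$. Lemma~\ref{l.basic}(3) bounds this function, which leaves finitely many choices for $\clg{\nabla f}$. This gives (2).

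If $\sss(A)\neq\emptyset$, then $A-\ep I\in\Gamma$ for all $\ep>0$. By (2) there is also a pattern $f$ of rational slope, and $u=\clg f$ has periodic Laplacian. Conversely, if $A\in\bG$ and $\lambda>0$, some stable $u$ has $u\ge q_A-\frac\lambda4|x|^2$. Apply Lemma~\ref{l.contact} at a minimum point of $u-q_A+\frac\lambda2|x|^2$.
\end{proof}

\begin{lemma}[Gluing]\label{l.glue}
Let $q:V\to\R$, $R>r$ and $a,a'\in\R$. Suppose that for each vertex $x_0$ there is a supersolution $W_{x_0}$ such that $W_{x_0}-q$ is at most $a$ at $x_0$, at least $a'$ where $|x-x_0|\le R$, and greater than $a$ where $R-r<|x-x_0|\le R$. Then some supersolution is at least $q+a'$.
\end{lemma}

\begin{proof}
Let $U(x)=\min\{W_{x_0}(x):|x-x_0|\le R\}$, so that $q+a'\le U\le q+a$. The minimum at $x$ is attained by some $x_0$ with $|x-x_0|\le R-r$. Then $U\le W_{x_0}$ at the neighbors of $x$, which gives \eqref{e.super} at $x$.
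\end{proof}

\section{Matrices of small excess}\label{s.excess}

Theorem~\ref{t.excess} follows from Proposition~\ref{p.slopes}(3) and the case $j=0$ of the next result.

\begin{proposition}\label{p.degree}
Let $A$ be rational, and let $y_1,\dots,y_j\in\Lambda_A$ be linearly independent, with $0\le j\le d-1-\kappa(A)$. For any $c_1,\dots,c_j\in\R$ there is $b\in\sss(A)$ with $b\cdot y_i=c_i$ for all $i$.
\end{proposition}

\begin{proof}
Let $X=G/\Lambda_A$ have $n$ vertices and $m$ edges, put $g=m-n+1$, and fix a vertex $o$ of $X$. A \emph{flow} is an antisymmetric function $J$ on directed edges, and $\dv J(x)=\sum_{e\in E(x)}J(e)$. We identify flows on $X$ with periodic flows on $G$.

Translation by $y\in\Lambda_A$ changes $\nabla q_A$ by the divergence-free integer flow $e\mapsto Ay\cdot e$. So there is an integer flow $J$ on $G$ for which $J-\nabla q_A$ is periodic, and then $\dv J$ is periodic. By adding integer flows along paths in $X$, we arrange that $\dv J=\deg-1$ away from $o$. The sum of $\dv J$ over $X$ equals that of $\Delta q_A$, which is $m+\kappa(A)$. The sum of $\deg-1$ is $2m-n$. Hence $\kappa(A)$ is an integer, and
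\begin{equation}\label{e.spare}
\dv J=\deg-1-(g-1-\kappa(A))\,\delta_o\le\deg-1-k\,\delta_o,\qquad k:=g-d+j .
\end{equation}

The displacement map $H_1(X,\Z)\to\Lambda_A$ is onto, because $G$ is connected. Its kernel has rank $g-d$. Choose closed walks $z_1,\dots,z_k$ in $X$ based at $o$, so that the first $g-d$ form a basis of the kernel and the last $j$ have displacements $y_1,\dots,y_j$. Regarded as flows, they are linearly independent.

Let a particle run around $z_i$ at constant speed, making one circuit per unit time. Let $\pi_i(s)$ be the flow that it traces between times $0$ and $s\in\R$. Then $\pi_i$ is continuous and $\pi_i(s+1)=\pi_i(s)+z_i$. For $s\in\R^k$ put
\[
\omega(s)=J+\sum_{i=1}^k\pi_i(s_i).
\]
We claim that for every $s$ and every $x$,
\begin{equation}\label{e.omega}
\sum_{e\in E(x)}\clg{\omega(s)(e)}\le\deg x-1 .
\end{equation}
Indeed, $\pi_i(s_i)$ is an integer flow with divergence $\delta_o-\delta_{p_i}$, plus a fraction in $[0,1)$ of the unit flow along an edge leaving the vertex $p_i$. After rounding up, that fraction adds at most $1$ to the sum at $p_i$ and nothing elsewhere. So the left side of \eqref{e.omega} is at most $\dv J(x)+k\delta_o(x)$, and \eqref{e.spare} proves the claim.

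Let $\Phi_i(s)$ be the sum of the periodic flow $\omega(s)-\nabla q_A$ along $z_i$. The map $\Phi:\R^k\to\R^k$ is continuous. It differs by a bounded amount from multiplication by the Gram matrix of $z_1,\dots,z_k$, which is invertible. By Brouwer's fixed point theorem, $\Phi$ is onto. Choose $s$ with $\Phi(s)=(0,\dots,0,c_1,\dots,c_j)$.

Now $\omega(s)-\nabla q_A$ sums to zero along every closed walk of $G$, so it equals $\nabla\psi$ for some $\psi:V\to\R$. Since it is periodic, $\psi=b\cdot x+\varphi$ with $\varphi$ periodic, and $b\cdot y_i=c_i$. By \eqref{e.omega}, the function $q_A+\psi$ is a pattern of slope $b$.
\end{proof}

Theorem~\ref{t.excess} gives the first inclusion in
\begin{equation}\label{e.slab}
\{T\le m_0\}\subset\bG\subset\{T\le2m_0-n_0\}.
\end{equation}
The second follows for rational matrices by summing the Laplacian of a pattern over the torus, and rational matrices are dense in $\bG$. Since $\bG$ is closed downward, $\partial\bG$ is a Lipschitz graph over the traceless matrices.

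\begin{proof}[Proof of Corollary~\ref{c.lattice}]
(1) Translating a circle by $(2,0)$ adds a traceless integer matrix to \eqref{e.circle}, so it suffices to treat one band. Give a circle the coordinates $(\bar c,c,ca,cb)$, where $\bar c=c(a^2+b^2)-1/c$. The two lines of the band and the unit circles centered at $(1,0)$ and $(1,2)$ have coordinates
\[
(0,0,-1,0),\quad(4,0,1,0),\quad(0,1,1,0),\quad(4,1,1,2).
\]
All other circles arise by repeatedly replacing one member of a tangent quadruple by twice the sum of the other three minus itself \cite{LMW}. By induction $c$ is an integer, $ca$ is odd, $cb$ is even, and $4\mid\bar c$.

Write \eqref{e.circle} as $P=I+B$. Then $cB$ has integer entries, and $c\det B=-\bar c/4$ is an integer. By the Smith normal form, $N(P)$ is the least common denominator of the minors of $B$, so it divides $c$. Since $\kappa(P)=N(P)/c$ is a positive integer, it equals $1$.

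(2) Here $\Lambda_A=\{y:v\cdot y\equiv0\bmod N\}$, so $\kappa(A)=1$ and $A\in\bG$. For density it suffices to show that the numbers $v_iv_j/N$, for $i\le j$ and $i<d$, become jointly equidistributed modulo $1$ as $N\to\infty$. Here $v$ runs over the $(1+o(1))N^{d-1}$ solutions of $|v|^2\equiv1$ modulo $N$. Let $Q\neq0$ be an integer quadratic form with no $v_d^2$ term, and let $\chi(t)=e^{2\pi it/N}$. Then
\[
\sum_{|v|^2\equiv1}\chi(Q(v))=\frac1N\sum_{s\bmod N}\chi(-s)\sum_{v\bmod N}\chi\bigl(Q(v)+s|v|^2\bigr).
\]
For large $N$ the form $Q+s|v|^2$ is never zero modulo $N$, and it is nondegenerate for all but at most $d$ values of $s$. The Gauss sum of a form of rank $\rho$ has modulus $N^{d-\rho/2}$. So the total is at most $N^{d/2}+dN^{d-3/2}=o(N^{d-1})$, and Weyl's criterion applies. Finally, $A-I/(dN)$ has trace $d$ and is interior to $\bG$, while \eqref{e.slab} gives $\trace\ge d$ on $\partial\bG$.
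\end{proof}

\section{Rational points on null lines}\label{s.rational}

\begin{proof}[Proof of Theorem~\ref{t.rational}]
Let the line be $A_t=A_0+t\,w\otimes w$. Scale $w$ so that $h(x)=w\cdot x$ is integer-valued on $V$. Since $T(w\otimes w)>0$, it follows from \eqref{e.slab} that there is $t_0\in\R$ such that $A_t$ is interior to $\bG$ exactly when $t<t_0$. Moreover $T(A_{t_0})\ge m_0$. It suffices to find a rational $t_*\ge t_0$ with $A_{t_*}\in\bG$.

For rational $A$, the set $\Lambda^0_A=\{y\in\Lambda_A:q_A(y)\in\Z\}$ is a subgroup of finite index. For $y$ in this subgroup, \eqref{e.shift} preserves stable functions. Choose a lattice $\Lambda'\subset\Lambda^0_{A_0}\cap w^\perp$ of rank $d-1$, and $z\in\Lambda^0_{A_0}$ with $p:=h(z)>0$. Take them so sparse that no edge joins two vertices equivalent under $\Lambda'+\Z z$.

The quotient $X=G/\Lambda'$ is a cylinder, on which $z$ acts by translation and $h$ is harmonic. Call $\psi:X\to\R$ \emph{legal} if $q_{A_0}+\psi$ is stable on $G$. This is a local condition. It is preserved by translation by $z$ and by adding elements of $\Z+\Z h$.

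\smallskip
\emph{Step 1: legal functions with bounded Laplacian.} Let $t<t_0$ be rational, with $T(A_t)>m_0-n_0$. Choose $k\ge1$ with $kz\in\Lambda^0_{A_t}$ and $tkp\in2\Z$. Since $A_t$ is interior to $\bG$, there is a stable $u\ge q_{A_t}$. Taking the minimum of its shifts \eqref{e.shift}, we may assume that $u-q_{A_t}$ is periodic under $\Lambda'+\Z kz$.

On the finite quotient by this lattice, regard $\deg-1-\Delta u\ge0$ as a configuration of chips. It has $2m_0-n_0-T(A_t)<m_0$ chips per fundamental domain of $\Z^d$, hence fewer chips than edges. Firing a vertex of this configuration amounts to lowering $u$ by $1$ on an orbit. The firing terminates \cite{BLS}, and leaves $0\le\Delta u\le\deg-1$. So $\psi=u-q_{A_0}$ is legal, $\psi-\frac t2h^2$ is $kz$-periodic, and $|\Delta\psi|\le C$ with $C$ independent of $t$.

\smallskip
\emph{Step 2: these functions are locally almost affine in $h$.} Define windows $W_j=\{x\in X:jp\le h(x)<(j+M)p\}$. Here $M\ge3$ is so large that every vertex lies in some window together with all its neighbors. Let
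\[
o_j(\psi)=\min_{a,b\in\R}\ \max_{W_j}|\psi-a-bh| .
\]
For the functions of Step 1, $o_j$ is periodic in $j$. We claim that $o_j\le C'$, with $C'$ independent of $j$ and $t$.

Suppose not, and take a sequence with $\max_jo_j\to\infty$. Translate so that the maximum occurs at $j=0$, subtract the best affine function on $W_0$, and divide by $o_0$. The resulting functions are locally bounded, because $h$ is nonconstant on the overlap of consecutive windows. A subsequence converges to a harmonic function $\psi$ with $o_0=1$ and all $o_j\le1$.

Write $D\psi=\psi(\cdot+z)-\psi$. Then $D^2\psi$ is a bounded harmonic function on the recurrent graph $X$, so it is constant. Hence $D\psi-ch$ is periodic and harmonic for some $c$, so it too is constant. The flux of a harmonic function out of $\{h<s\}$ does not depend on $s$. It is therefore zero for $D\psi$, while it is positive for $h$. Thus $c=0$ and $D\psi$ is constant. Repeating the argument shows that $\psi$ is affine in $h$, contrary to $o_0=1$.

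\smallskip
\emph{Step 3: a finite directed graph.} The restrictions to $W_0$ of legal functions with $o_0\le C'$ fall into finitely many classes modulo $\Z+\Z h$. Take one representative of each class as a node. Draw an arc $\sigma\to\sigma'$ with label $b\in\Z$ if for some $a\in\Z$,
\[
\sigma(x+z)=\sigma'(x)+a+b\,h(x)\qquad\text{whenever }x,\,x+z\in W_0 .
\]
The pair $(\sigma,\sigma')$ determines $a$ and $b$. A two-sided walk $(\sigma_j)$ gives a legal function through the formula
\begin{equation}\label{e.walk}
\psi(x+jz)=\sigma_j(x)+a_j+b_jh(x),\qquad x\in W_0,
\end{equation}
where $b_{j+1}=b_j+b$ and $a_{j+1}=a_j+b_jp+a$ along each arc. If the walk repeats a cycle with mean label $tp$, then $\psi=\frac t2h^2+O(1+|h|)$, and so $A_t\in\bG$.

Conversely, by Step 2 each function from Step 1 has the form \eqref{e.walk}. Its walk has period $k$ and mean label $tp$, since $\psi(\cdot+kz)-\psi=tkp\,h+\frac t2(kp)^2$.

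Let $t_*p$ be the largest mean label of a closed walk. It is attained on a simple cycle, so $t_*$ is rational and $A_{t_*}\in\bG$. Also $t_*\ge t$ for every $t$ allowed in Step 1, so $t_*\ge t_0$.
\end{proof}

\section{Algebraic pieces of the sandpile PDE}\label{s.MA}

\begin{proof}[Proof of Theorem~\ref{t.MA}]
Let $F$ vanish on the open subset $U$ of $\partial\bG$. Any polynomial that vanishes on a nonempty open subset of $U$ is divisible by $F$. Otherwise a Lipschitz hypersurface would lie in an algebraic set of codimension two.

\smallskip
\emph{Step 1: $F$ is rational.} There are $A_1\in U$ and $w_1\in\R^d$ such that $t\mapsto F(A_1+t\,w_1\otimes w_1)$ is not identically zero. If not, $F$ would divide, and hence equal, each of its translates by matrices of rank one. These matrices span $S_d$, so $F$ would be constant.

For small $\ep>0$, the segment $A_1+[-\ep,\ep]\,w_1\otimes w_1$ meets $\partial\bG$ only at $A_1$. As $\bG$ is closed downward, the lower endpoint is interior to $\bG$ and the upper endpoint is outside $\bG$. This persists for all $(A,w)$ near $(A_1,w_1)$. For such pairs the line $A+\R\,w\otimes w$ meets $\partial\bG$ only at points of $U$ close to $A_1$. Theorem~\ref{t.rational} now gives:
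\begin{equation}\label{e.root}
\text{for rational $(A,w)$ near $(A_1,w_1)$, some $t\in\Q$ has $A+t\,w\otimes w\in U$.}
\end{equation}
Here $\ep$ is arbitrarily small, and any nearby point of $U$ can play the role of $A_1$. So rational points are dense in an open subset of $U$. The polynomials of degree at most $\deg F$ that vanish at these points are the multiples of $F$, and they are the solutions of a rational linear system. We may therefore scale $F$ to have rational coefficients.

\smallskip
\emph{Step 2: $F$ is affine on null lines.} The polynomial $F(A+t\,w\otimes w)$ is irreducible in $\Q[A,w,t]$, being the image of $F$ under an automorphism of this ring. It has degree $k\ge1$ in $t$. By Hilbert's irreducibility theorem \cite[Chapter 3]{Serre}, the rational pairs $(A,w)$ for which it remains irreducible of degree $k$ in $\Q[t]$ are dense in the real topology. By \eqref{e.root}, one such specialization has a rational root. Hence $k=1$.

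\smallskip
\emph{Step 3: $F$ is a combination of minors.} This step is classical (compare \cite{BCO}), and we include a short argument. The polynomials that are affine on every line $A+\R\,w\otimes w$ form a representation of $GL_d$ under $A\mapsto g^tAg$. This representation is generated by its highest weight vectors. By Gaussian elimination, a highest weight vector is a multiple of a monomial $\delta_1^{k_1}\cdots\delta_d^{k_d}$ in the leading principal minors. The monomial has degree $\sum k_i$ in the entry $A_{11}$, so it is $1$ or a single $\delta_i$. These generate the span of all minors. Since $F$ is rational, a multiple of it is an integer combination of minors.
\end{proof}

\section{Isolated peaks}\label{s.peaks}

\subsection{Necessary conditions}
We first prove the part of Theorem~\ref{t.peaks} that holds on all graphs. Let $P$ be an isolated peak. The irreducible polynomial $\det(A-P)$ vanishes on $\partial\bG$ near $P$, so by Theorem~\ref{t.MA} it is a multiple of a rational polynomial. Its leading part is $\det A$, so it is itself rational. Its part of degree $d-1$ is $-\trace(P\operatorname{adj}A)$. The entries of $\operatorname{adj}A$ on and above the diagonal are linearly independent, so $P$ is rational. Proposition~\ref{p.slopes} gives $\sss(P)\neq\emptyset$.

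If $\kappa(P)\le d-2$, then Proposition~\ref{p.degree} with $j=1$ makes $\sss(P)$ uncountable. The next lemma therefore gives both remaining assertions.

\begin{lemma}\label{l.crease}
If $P$ is rational and $\sss(P)/L$ is infinite, then there are arbitrarily small matrices $B\not\le0$ with $P+B\in\Gamma$.
\end{lemma}

\begin{proof}
By Proposition~\ref{p.slopes}(2), there are a bound $I$ and patterns $f_0,f_1$ of different slopes $b_0,b_1$ with $\nabla f_0,\nabla f_1\le I$. The inequality $\nabla f\le I$ is preserved by maxima. So $\max(f_0+c_0,f_1+c_1)$ is a supersolution for all constants $c_0,c_1$. We glue such convex creases together.

Put $\beta=b_1-b_0$. Choose a unit vector $\nu$ such that $\beta\cdot\nu\ne0$ and $L\cdot\nu$ is dense in $\R$, and let $\Pi$ be the orthogonal projection onto $\nu^\perp$. The open set $L+\nu^\perp+(-\frac14,\frac14)\beta$ is all of $\R^d$. By compactness of $\R^d/L$, there is $K$ such that every vector can be written as
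\begin{equation}\label{e.decomp}
\tfrac12(b_0+b_1)+s\beta+\ell+v,\qquad|s|\le\tfrac14,\quad\ell\in L,\quad v\in\nu^\perp,\quad|v|\le K .
\end{equation}

Fix $\lambda>0$ and let $B=-\lambda\Pi+\delta\,\nu\otimes\nu$, with $0<\delta<\lambda$ to be chosen. Given a vertex $x_0$, write $Bx_0$ in the form \eqref{e.decomp}, and put
\[
W_{x_0}(x)=\max_{i=0,1}\bigl(f_i(x)-b_i\cdot x_0\bigr)+\ell\cdot(x-x_0)+q_B(x_0).
\]
Let $C$ bound both functions $|f_i-q_P-b_i\cdot x|$, and write $\xi=x-x_0$. Then $W_{x_0}-q_{P+B}$ is at most $C$ at $x_0$, and everywhere
\[
W_{x_0}-q_{P+B}\ge-C+\Bigl(\tfrac14|\beta\cdot\xi|-K|\Pi\xi|+\tfrac\lambda2|\Pi\xi|^2\Bigr)-\tfrac\delta2|\xi|^2 .
\]
The bracket tends to infinity with $|\xi|$. Choose $R$ so that it exceeds $2C+1$ for $|\xi|\ge R-r$, and then choose $\delta<R^{-2}$. Lemma~\ref{l.glue} gives a supersolution above $q_{P+B}$ minus a constant. Hence $P+B\in\Gamma$.
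\end{proof}

\subsection{Rigid patterns}
Let $f$ be a pattern. An edge is a \emph{tie} if $\nabla f$ is an integer on it. The \emph{slack} at $x$ is
\[
s(x)=\deg x-1-\sum_{e\in E(x)}\clg{\nabla f(e)}\ge0 .
\]
Ties and slack are periodic. A set $Z\subset V$ is \emph{loose at} $x\in Z$ if at most $s(x)$ ties lead from $x$ out of $Z$. It is \emph{loose} if this holds at all its vertices. The loose sets are those on which $f$ can be lowered slightly without violating \eqref{e.super}.

\begin{definition}
A pattern is \emph{rigid} if no nonempty loose set lies in a half-space. A rational matrix $P$ is \emph{rigid} if $\sss(P)/L$ is finite and nonempty, and every admissible slope has a rigid pattern.
\end{definition}

\begin{proposition}\label{p.rigid}
On any periodic graph, a rigid matrix is an isolated peak.
\end{proposition}

\begin{proof}
Let $P$ be rigid. Since $P^\downarrow\subset\bG$, it suffices to find $\lambda>0$ such that $B\le0$ whenever $\|B\|\le\lambda/2$ and some stable $u$ satisfies $u\ge q_{P+B}$. We will turn $u-q_P$ into an exactly concave function.

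\smallskip
\emph{Step 1: constants.} Choose rigid patterns $f_\beta$ for $\beta\in\sss(P)$, with $f_{\beta+\ell}=f_\beta+\ell\cdot x$ for $\ell\in L$. Let $C_0$ bound all the functions $|f_\beta-q_P-\beta\cdot x|$. Let distinct admissible slopes be more than $3\gamma>0$ apart. Each $\beta$ is rational by Proposition~\ref{p.slopes}(2), so $f_\beta$ takes finitely many values modulo $1$. Hence there is $\theta>0$ such that distinct values of $u-f_\beta$ differ by at least $\theta$, for all integer-valued $u$ and all $\beta$.

There is $\rho$ such that every nonempty loose set of every $f_\beta$ meets every open ball of radius $\rho$. Otherwise, take loose sets that miss larger and larger balls, and enlarge each ball until it touches its set. Translating the touching point to a fixed vertex, we obtain in the limit a nonempty loose set in a half-space.

By compactness again, there is $R\ge2\rho+1$ with the following property. If $x\in Z$ and $Z$ is loose at all its vertices within distance $R$ of $x$, then $Z$ meets every open ball of radius $\rho$ centered within $\rho+1$ of $x$.

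Put $C_1=C_0+\rho\gamma$. Choose $\eta$ and then $\lambda$ so small that Lemma~\ref{l.contact} holds with $C=2C_1$, and
\begin{equation}\label{e.small}
\eta+\lambda(R+r)<\min\{\gamma,\ \theta/(R+r)\}.
\end{equation}

\smallskip
\emph{Step 2: an envelope.} For $z\in\R^d$ let
\[
E_z(x)=(u-q_P)(x)+\tfrac\lambda2|x-z|^2,\qquad E(z)=\min_{x\in V}E_z(x).
\]
The minimum exists because $\|B\|\le\lambda/2$. Put $\psi(\xi)=\frac\lambda2(|\xi|-\rho)_+^2$, and define
\begin{equation}\label{e.H}
H(z)=\min\Bigl\{(u-f_\beta)(x)+\beta\cdot z-\frac{|\beta|^2}{2\lambda}+\psi(\xi)\Bigr\},\qquad\xi=x-z+\frac\beta\lambda .
\end{equation}
The minimum is over the pairs $(\beta,x)\in\sss(P)\times V$ with $\lambda|\xi|\le\gamma$. Completing the square, and using $0\le\frac\lambda2|\xi|^2-\psi(\xi)\le\lambda\rho|\xi|$, we see that the expression in braces is within $C_1$ of $E_z(x)$.

If $E_z(x)\le E(z)+2C_1$, then Lemma~\ref{l.contact} shows that $\lambda(z-x)$ is within $\eta$ of an admissible slope. Applied to a minimizer of $E_z$, this gives an allowed pair in \eqref{e.H}, so $|H-E|\le C_1$. Now let $(\beta,x)$ attain the minimum in \eqref{e.H}. Then $E_z(x)\le E(z)+2C_1$, and $\lambda(z-x)=\beta-\lambda\xi$. The choice of $\gamma$ forces the nearby admissible slope to be $\beta$. Thus $\lambda|\xi|\le\eta$.

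\smallskip
\emph{Step 3: concavity.} Let $v=u-f_\beta$. By \eqref{e.small}, every pair $(\beta,x')$ with $|x'-x|\le R+r$ is allowed in \eqref{e.H}, and its value of $\psi$ differs from $\psi(\xi)$ by less than $\theta$. Minimality gives $v(x')>v(x)-\theta$, and hence $v(x')\ge v(x)$.

Let $Z=\{x':v(x')=v(x)\}$. On an edge leaving a vertex of $Z$ within distance $R$ of $x$, we have $\nabla u\ge\clg{\nabla f_\beta}$. The inequality is strict on ties that lead out of $Z$. Since $u$ is stable, $Z$ is loose at these vertices. So $Z$ meets every open ball of radius $\rho$ centered within $\rho+1$ of $x$.

If $|\xi|>\rho$, use the ball centered at $x-\rho\,\xi/|\xi|$. It contains a point of $Z$ with a smaller value of $\psi$, contrary to minimality. Thus $|\xi|\le\rho$ and $\psi(\xi)=0$. For $|z'-z|\le1$, use the ball centered at $z'-\beta/\lambda$. It contains a point of $Z$, which as a competitor for $H(z')$ gives
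\[
H(z')\le H(z)+\beta\cdot(z'-z).
\]
Since $z$ was arbitrary, the sequence $H(k\nu)$, $k\in\Z$, is concave for every unit vector $\nu$.

Finally, suppose $B\nu=\mu\nu$ with $\mu>0$. From $u-q_P\ge q_B$ we get
\[
H(k\nu)\ge E(k\nu)-C_1\ge\frac{\lambda\mu}{2(\lambda+\mu)}\,k^2-C_1,
\]
which is impossible for a concave sequence. Hence $B\le0$.
\end{proof}

We will test rigidity with periodic data. For $\nu\ne0$, a \emph{$\nu$-clock} for a pattern of $P$ is a function $\tau:V\to\R\cup\{\infty\}$, not identically $\infty$, with two properties:
\begin{itemize}
\item $\tau(x+y)=\tau(x)+\nu\cdot y$ for all $y\in\Lambda_P$;
\item from each $x$ with $\tau(x)<\infty$, at most $s(x)$ ties lead to larger values of $\tau$.
\end{itemize}

\begin{lemma}\label{l.clock}
If a nonempty loose set $Z$ lies in $\{\nu\cdot x\le c\}$, then there is a $\nu$-clock that is finite on $Z$. Conversely, a pattern with a clock is not rigid.
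\end{lemma}

\begin{proof}
Put $\tau(x)=\inf\{\nu\cdot y:y\in\Lambda_P,\ x\in Z+y\}$, which is at least $\nu\cdot x-c$. If $\tau(x)<\infty$, some translate $Z+y$ contains $x$ and contains no neighbor of $x$ with larger $\tau$. This translate is loose, which gives the second property. Conversely, the sublevel sets of a clock are loose and lie in half-spaces.
\end{proof}

\subsection{Plane graphs}
The next proposition and Proposition~\ref{p.rigid} complete the proof of Theorem~\ref{t.peaks}.

\begin{proposition}\label{p.plane}
On a periodic plane graph, a rational matrix $P$ with $\sss(P)/L$ finite and nonempty is rigid.
\end{proposition}

\begin{proof}
Fix $\beta\in\sss(P)$ and a pattern $f_0$ of slope $\beta$.

\smallskip
\emph{Step 1: a pattern with no finite loose set.} Let $\fff$ be the family of supersolutions that agree with $f_0$ outside a finite set. It is closed under minima and under $g\mapsto g^y-\beta\cdot y$ for $y\in\Lambda_P$. We claim that $g-f_0$ is bounded below, uniformly for $g\in\fff$.

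If not, take $g\in\fff$ with $\min(g-f_0)$ very negative. By Lemma~\ref{l.basic}(3), $g\le f_0-3$ on a fundamental domain $D$ of $\Lambda_P$. Choose $R$ so that $g=f_0$ at all vertices at distance more than $R-r$ from some point of $D$, and let $|\nu|\le1/R$. For each vertex $x_0$, choose $y\in\Lambda_P$ with $x_0+y\in D$, and put $W_{x_0}=g^y-\beta\cdot y+\nu\cdot x_0$. With $q=f_0+\nu\cdot x$ we have
\[
(W_{x_0}-q)(x)=(g-f_0)(x+y)-\nu\cdot(x-x_0).
\]
Lemma~\ref{l.glue} applies with $a=-3$, and shows that $\beta+\nu\in\sss(P)$. This contradicts the discreteness of $\sss(P)$ and proves the claim.

It follows that $f=\inf\fff$ is a pattern of slope $\beta$. Suppose that $f$ has a nonempty finite loose set $Z$. For small $\ep>0$, take $g\in\fff$ with $g\le f+\ep$ at all neighbors of $Z$. The function equal to $f-\ep$ on $Z$ and to $g$ elsewhere belongs to $\fff$, contrary to the definition of $f$.

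\smallskip
\emph{Step 2: this pattern is rigid.} Suppose that a nonempty loose set $Z$ lies in a half-plane, and let $\tau$ be the $\nu$-clock given by Lemma~\ref{l.clock}. Define $I=\clg{\nabla f}+1$ on the ties that lead from a finite value of $\tau$ to a larger value, and $I=\clg{\nabla f}$ on all other directed edges. Then $I$ is a bound and $\beta\in\sss_I$. As $\sss_I$ is convex and $\sss(P)$ is discrete, $\sss_I=\{\beta\}$.

Call a cycle \emph{tight} if $\beta$ gives equality in \eqref{e.polytope}. This means that $I=\nabla f$ on each of its edges. Because $\sss_I$ is a single point, for each $\nu'\ne0$ some tight cycle has $\nu'\cdot y_C>0$. So there are tight cycles $C_1,C_2$ with $\nu\cdot y_{C_1}>0$ and with $y_{C_2}$ not parallel to $y_{C_1}$. Their lifts to $G$ are two-sided periodic paths.

Once $\tau$ is finite at a vertex of a lifted tight cycle, it cannot increase further along that path. One circuit of $C_1$ would increase it by $\nu\cdot y_{C_1}$, so $\tau=\infty$ on all lifts of $C_1$. Since $G$ is a plane graph, each lift of $C_2$ shares vertices with lifts of $C_1$, and does so periodically along its length. Hence $\tau=\infty$ on all lifts of $C_2$ as well.

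Thus $Z$ avoids both families of paths. By planarity, each connected component of $Z$ is confined to a strip parallel to $y_{C_1}$ and to a strip parallel to $y_{C_2}$, so it is finite. A component of a loose set is loose, and this contradicts Step 1.
\end{proof}

\section{Peaks of the cubic lattices}\label{s.product}

\begin{proof}[Proof of Theorem~\ref{t.product}]
By Proposition~\ref{p.rigid} it suffices to show that $P$ is rigid. Write $x=(x^1,\dots,x^k)$, where $x^j\in\Z^{d_j}$ and $d_j$ is the size of $P_j$.

Each $P_j$ is rigid on $\Z^{d_j}$. For $d_j=2$, it is an isolated peak by \cite{LPS17}, so Theorem~\ref{t.peaks} and Proposition~\ref{p.plane} apply. For $d_j=1$ we use the same definitions on the graph $\Z$. The patterns are then $\frac12x^2+bx+c$ with $b\in\frac12+\Z$. They have no slack and all their edges are ties, so they are rigid.

The function $\frac12(k-1)x_1(x_1+1)$ is integer-valued and has Laplacian $k-1$. Subtracting it shifts all slopes equally and preserves ties and slack. We may thus replace $P$ by $P_1\oplus\dots\oplus P_k$, provided that we replace \eqref{e.super} by
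\begin{equation}\label{e.blocks}
\sum_{e\in E(x)}\clg{\nabla f(e)}\le\sum_{j=1}^k(2d_j-1).
\end{equation}

\smallskip
\emph{Step 1: slopes.} A sum of patterns for the $P_j$ satisfies \eqref{e.blocks}. Conversely, let $f$ be a pattern of slope $(b^1,\dots,b^k)$ for \eqref{e.blocks}, and fix $j$. Put $g_i=q_{P_i}+b^i\cdot x^i$. Since $\clg{a+h/2}+\clg{-a+h/2}\ge\clg h$, at each vertex of $\Z^{d_i}$ we have
\[
\sum_e\clg{\nabla g_i(e)}\ge\sum_l\clg{(P_i)_{ll}}\ge2d_i-1 .
\]
The last inequality uses $\trace P_i>2$ when $d_i=2$.

Let $\bar f(x^j)$ be the minimum of the function $f-\sum_{i\ne j}g_i$ over the other blocks of coordinates, in which it is periodic. At a minimizer, $\nabla f\ge\nabla g_i$ on the edges of block $i\neq j$, and $\nabla\bar f\le\nabla f$ on the edges of block $j$. So \eqref{e.blocks} makes $\bar f$ a pattern for $P_j$ of slope $b^j$. Hence the admissible slopes form the product of the sets $\sss(P_j)$, which is finite modulo $\Z^d$.

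\smallskip
\emph{Step 2: an ordering of each factor.} Let $f_i$ be a rigid pattern for $P_i$, with slack $s_i$. Starting from all of $\Z^{d_i}$, delete in successive rounds every vertex $x$ that has at least $s_i(x)$ ties to vertices already deleted. By periodicity the process stops, leaving a set $Y$. From each $x\in Y$, fewer than $s_i(x)$ ties lead out of $Y$. Each vertex has at most one edge leaving a coordinate half-space, so $Y\cap\{x_1\le c\}$ is loose for every $c$. Rigidity gives $Y=\emptyset$.

Let $\theta_i(x)$ be the round in which $x$ is deleted. Then $\theta_i$ is periodic, and from each $x$ at least $s_i(x)$ ties lead to smaller values of $\theta_i$.

\smallskip
\emph{Step 3: rigidity.} The pattern $\sum_if_i(x^i)$ has slack $\sum_is_i(x^i)$. Suppose that it is not rigid. By Lemma~\ref{l.clock} it has a $\nu$-clock $\tau$, with $\nu^j\neq0$ for some $j$. Take $M>|\nu|$, and define
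\[
\bar\tau(x^j)=\min\Bigl\{\tau(x)+\sum_{i\ne j}\bigl(M\theta_i(x^i)-\nu^i\cdot x^i\bigr)\Bigr\}.
\]
The minimum is over the other blocks, in which the expression is periodic.

Let $x$ be a minimizer with finite value. Along an edge of block $i\ne j$ on which $\theta_i$ decreases, the function $M\theta_i-\nu^i\cdot x^i$ strictly decreases, so $\tau$ strictly increases. This accounts for at least $\sum_{i\neq j}s_i(x^i)$ ties from $x$ to larger values of $\tau$. So at most $s_j(x^j)$ such ties lie in block $j$. If $\bar\tau$ increases along an edge from $x^j$, then $\tau$ increases along the corresponding edge from $x$. Hence $\bar\tau$ is a $\nu^j$-clock for $f_j$, contrary to the rigidity of $f_j$.

Finally, the traces of these peaks take infinitely many values, because the curvatures in $\mathcal B$ are unbounded.
\end{proof}

\section{Further Questions}\label{s.Q}

Theorem~\ref{t.MA} says which algebraic pieces can occur in $\partial\bG$, but not how much of $\partial\bG$ they fill. On $\Z^2$ they fill a dense open subset.

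\begin{question}
On every periodic plane graph, is $\partial\bG$ the closure of its Monge--Amp\`ere pieces? Is this so for $\Z^3$?
\end{question}

Planarity entered the proof of Theorem~\ref{t.peaks} only to make tight cycles intersect. In higher dimensions they can avoid one another.

\begin{question}
On a general periodic graph, is every rational $P$ with $\sss(P)/L$ finite and nonempty an isolated peak?
\end{question}

On $\Z^2$, the theorem of \cite{LPS17} and Corollary~\ref{c.lattice} show that the matrices of excess $1$ generate all of $\bG$. For $d\ge3$, Theorem~\ref{t.product} gives isolated peaks of arbitrarily large excess, so Theorem~\ref{t.excess} cannot be the only source of peaks.

\begin{question}
Which matrices of excess $d-1$ are isolated peaks for $\Z^d$? Are there infinitely many, up to integer matrices, that are not direct sums?
\end{question}

\end{document}
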